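\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\oo}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\ee}{\epsilon}
\newcommand{\Na}{\nabla}
\newcommand{\La}{\Lambda}
\newcommand{\pbp}{\sqrt{-1}\partial\bar\partial}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ent}{Ent}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}

\title{Long time existence of the Calabi flow on K\"ahler surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Calabi flow on a compact K\"ahler surface exists for all time, for every smooth initial metric. This is Chen's conjecture in complex dimension two. If the K\"ahler class contains an extremal metric, the flow converges to it modulo automorphisms. In every dimension $n\geq 2$, we show that the flow extends as long as its scalar curvature is bounded in $L^n(\log L)^{5n+1}$.
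\end{abstract}

\tableofcontents

\section{Introduction}

Consider a compact connected K\"ahler manifold $(M,\oo_g)$ of complex dimension $n$, and write $\oo_\vp=\oo_g+\pbp\vp$. The Calabi flow \cite{Cal} is the equation
\begin{equation}
\frac{\partial\vp(t)}{\partial t}=R(\oo_{\vp(t)})-\underline R,
\end{equation}
where $R$ is the scalar curvature and $\underline R$ is its average. It decreases the Calabi energy, and it is the gradient flow of the $K$-energy.

For $n=1$ the flow exists for all time and converges, by Chru\'sciel \cite{Chru}, Chen \cite{Chen1} and Struwe \cite{Stru}. In higher dimensions Chen-He \cite{CH1} proved short time existence. Streets \cite{St2,St3} constructed a global weak flow, which Berman-Darvas-Lu \cite{BDL} realized in the space of finite energy potentials.

Chen \cite{Chen2} conjectured that the smooth flow never develops a singularity in finite time. The flow is known to extend under a bound for the Ricci curvature (Chen-He \cite{CH1}), for the scalar curvature (Chen-Cheng \cite{CC}), for $\|R\|_{L^p}$ with $p>n$ (Li-Zhang-Zheng \cite{LZZ}), or for certain space-time integrals of $R$ and $\Delta R$ (Li-Zhang \cite{LZ}). A recent preprint \cite{OAI} gives a counterexample to the conjecture on $\mathbb{CP}^{10}$. On surfaces, Li-Wang-Zheng \cite{LWZ2}, building on Chen-He \cite{CH2}, proved that the flow extends if the Sobolev constants stay bounded. They deduced long time existence in certain K\"ahler classes when the Calabi energy is below an explicit threshold; see also \cite{LWZ3}.

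Li-Zhang-Zheng \cite{LZZ} asked what happens at the critical exponent $p=n$, in particular for $n=2$, where the $L^n$ bound is automatic. We answer this question for surfaces. Our first result replaces the $L^p$ condition in \cite[Theorems 1.1 and 1.2]{LZZ} by one which is critical up to a logarithm.

\begin{theo}\label{theo:1}
Let $(M,\oo_g)$ be a compact K\"ahler manifold of dimension $n\geq2$. Suppose that a K\"ahler metric $\oo_\vp$, with $\oo_\vp^n=e^F\oo_g^n$, satisfies $\int_MF\,\oo_\vp^n\leq B$ and
\begin{equation}\label{eq:orlicz}
\int_M|R(\oo_\vp)|^n\log^{5n+1}\big(e+|R(\oo_\vp)|\big)\,\oo_\vp^n\leq B.
\end{equation}
Then $C^{-1}\oo_g\leq\oo_\vp\leq C\oo_g$, where $C$ depends only on $\oo_g$ and $B$. Moreover, a Calabi flow on $[0,T)$, $T<\infty$, which satisfies \eqref{eq:orlicz} uniformly in $t$ extends past time $T$.
\end{theo}

On a surface we show that \eqref{eq:orlicz} always holds on finite time intervals. This gives our main result, which requires no assumption on the curvature, the Sobolev constant, the class or the energy.

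\begin{theo}\label{theo:2}
On a compact K\"ahler surface, the Calabi flow starting from any smooth K\"ahler metric exists and is smooth for all $t\in[0,\infty)$.
\end{theo}

When an extremal metric exists, the estimates are uniform in time.

\begin{theo}\label{theo:3}
Let $M$ be a compact K\"ahler surface with an extremal metric $\oo_e$. For every initial metric in $[\oo_e]$, the Calabi flow has uniformly bounded curvature on $[0,\infty)$, and $\rho_t^*\oo_{\vp(t)}\to\oo_e$ smoothly for suitable automorphisms $\rho_t$. If the initial metric is invariant under the imaginary part of the extremal vector field, the modified Calabi flow converges exponentially fast to an extremal metric. In particular, if $\oo_e$ has constant scalar curvature, then every Calabi flow in $[\oo_e]$ converges exponentially fast to a metric of constant scalar curvature.
\end{theo}

Theorem \ref{theo:3} confirms Donaldson's conjectural picture \cite{Don} for surfaces with an extremal class. For $n=2$ it removes the curvature hypothesis from \cite[Theorem 1.3]{LZZ}. Convergence results on extremal surfaces, assuming long time existence, were obtained earlier by Li-Wang-Zheng \cite{LWZ1}. We do not settle the case $p=n\geq3$, and the exponent $5n+1$ is not meant to be sharp.

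The difficulty in Theorem \ref{theo:2} is that $R^2$ may concentrate as $t\to T$, and that without a Sobolev bound the metrics may collapse where it does. We therefore study the distribution function of $R$ instead of the geometry of bubbles. There are three ingredients. First, by the convexity of the $K$-energy, this distribution varies slowly with $\log(T-t)$. Second, a level set estimate, which needs only $L^1$ control of $R$, shows that almost no energy is carried by values of $|R|$ far above $(T-t)^{-1/2}$. Third, the energy carried by values far below $(T-t)^{-1/2}$ survives until time $T$, up to an error controlled by the present rate of dissipation. This uses a Bochner inequality in which no Sobolev constant appears. So any concentrating energy has to follow the level $(T-t)^{-1/2}$, and this is too fast for the first ingredient.

Our use of auxiliary Monge-Amp\`ere equations comes from Chen-Cheng \cite{CC} and Guo-Phong-Tong \cite{GPT}, and the proof of Theorem \ref{theo:1} starts from the inequalities of \cite{CC,LZZ}. Section 2 contains the estimates which lead to \eqref{eq:orlicz} on surfaces. The three theorems are proved in Section 3.

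\section{Estimates}

\subsection{Notation and known results}

We scale so that $\int_M\oo_g^n=1$. Let $\cH$ be the space of smooth K\"ahler potentials. For $\vp\in\cH$ put $\mu_\vp=\oo_\vp^n=e^F\oo_g^n$ and $r=R-\underline R$. Unless indicated otherwise, $\Delta=\tr_\vp\pbp$, $\Na$, the curvature, the norms $\|\cdot\|_p$ and integrals of functions all refer to $\oo_\vp$ and $\mu_\vp$. We write
\[
\Ent(\vp)=\int F,\quad Ca(\vp)=\int r^2,\quad Z(\vp)=\int|r_{\bar i\bar j}|^2,\quad \cT_\La(\vp)=\big\|(|r|-\La)_+\big\|_2 .
\]
Along the flow we write $Ca(t)$ for $Ca(\vp(t))$, and so on. The $K$-energy $\cK$ and the Calabi energy satisfy $\frac{d}{dt}\cK=-Ca$ and $\frac d{dt}Ca=-2Z$.

By Tian \cite{Tian} there is $\alpha\in(0,1]$ with
\begin{equation}\label{eq:alpha}
\int_Me^{-\alpha\psi}\oo_g^n\leq C\qquad\text{for all }\psi\in\cH\text{ with }\sup\psi=0.
\end{equation}
Fix $\lambda\geq1$ with $\pm Ric(\oo_g)\leq(\lambda-1)\oo_g$, and set $G=F+\lambda(\sup\vp-\vp)\geq F$. From $\Delta F=-R+\tr_\vp Ric(\oo_g)$, and from \eqref{eq:alpha} and Jensen's inequality, we get
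\begin{equation}\label{eq:G}
\Delta G\geq-R-n\lambda+\tr_\vp\oo_g,\qquad \int G_+\leq C(1+\Ent(\vp)).
\end{equation}
We use the following results.

\medskip\noindent
(A) (Chen \cite{Chen0}, Darvas \cite{Dar}) Let $v=v(\vp,\phi)$ be the initial velocity of the weak geodesic on $[0,1]$ from $\vp\in\cH$ to $\phi\in\cH$. Then $\inf(\phi-\vp)\leq v\leq\phi-\vp$, and $v(\vp,\phi-c)=v-c$ for $c\in\mathbb R$. The $L^p$ path length distance is $d_p(\vp,\phi)=\|v\|_p$, and $\|\phi-\vp\|_2\leq Cd_2(\vp,\phi)$. The $d_2$-completion of $\cH$ is the finite energy class $\mathcal E^2$, and $d_2$-convergence implies weak convergence of Monge-Amp\`ere measures.

\medskip\noindent
(B) (Berman-Berndtsson \cite{BB}) For $\vp,\phi\in\cH$,
\begin{equation}\label{eq:slope}
\cK(\vp)-\cK(\phi)\leq\int r\,v(\vp,\phi)\leq Ca(\vp)^{1/2}d_2(\vp,\phi).
\end{equation}

\noindent
(C) (Streets \cite{St3}, Berman-Darvas-Lu \cite{BDL}) The Chen-Tian formula
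\begin{equation}\label{eq:CT}
\begin{split}
\cK(\vp+u)-\cK(\vp)={}&\Ent(\vp+u)-\Ent(\vp)+\underline R\int_0^1\!\!\int_Mu\,\oo_{\vp+\theta u}^n\,d\theta\\
&-\sum_{j=0}^{n-1}\int_Mu\,Ric(\oo_g)\wedge\oo_\vp^j\wedge\oo_{\vp+u}^{n-1-j}
\end{split}
\end{equation}
extends $\cK$ to bounded $\oo_g$-plurisubharmonic functions. Each such function is the $d_2$-limit of a sequence in $\cH$ along which $\cK$ converges to its value. A smooth Calabi flow satisfies, for $\psi\in\cH$ and $t<s$,
\begin{equation}\label{eq:EVI}
d_2(\vp(s),\psi)^2-d_2(\vp(t),\psi)^2\leq2\int_t^s\big(\cK(\psi)-\cK(\vp(t'))\big)\,dt'.
\end{equation}

\noindent
(D) (Yau \cite[Theorem 4]{Yau}) Let $f(x,y)>0$ be smooth on $M\times\mathbb R$ and nondecreasing in $y$. If $\int_Mf(x,\phi)\oo_g^n=1$ for some smooth $\phi$, then $\oo_\psi^n=f(x,\psi)\oo_g^n$ has a solution $\psi\in\cH$.

\medskip\noindent
(E) (Ko\l odziej \cite{Kol1,Kol2}) If $\oo_\psi^n=f\oo_g^n$, then $\osc\psi$ is bounded in terms of $\int_Mf\log^{n+1}(e+f)\oo_g^n$. For probability densities $f\in L^{3/2}(\oo_g^n)$ there is a continuous solution with $\sup\psi=0$, and $f\mapsto\psi$ is continuous from $L^{3/2}$ to $C^0$. Solutions in $\mathcal E^2$ are unique up to a constant \cite{GZ}.

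\medskip\noindent
(F) (Berman \cite{Ber}; see also Tosatti \cite{Tos}) If $f$ is smooth, the largest $\oo_\vp$-plurisubharmonic function $u\leq f$ has bounded Laplacian. We have $\oo_{\vp+u}^n=0$ on $\{u<f\}$, and $\pbp u=\pbp f$ almost everywhere on $\{u=f\}$.

\medskip
By (A), the energy terms in the formula \eqref{eq:CT} for $\cK(\vp)-\cK(0)$ are bounded by $C(1+d_2(0,\vp))$. Hence \eqref{eq:slope} gives
\begin{equation}\label{eq:ent}
\Ent(\vp)\leq C\big(1+Ca(\vp)^{1/2}\big)\big(1+d_2(0,\vp)\big).
\end{equation}
Along the flow, $d_2(\vp(t),\vp(s))\leq Ca(t)^{1/2}(s-t)$ for $t\leq s$. In particular, the entropy is bounded on finite time intervals.

On a surface, a real $(1,1)$-form $\gamma$ satisfies $2\gamma\wedge\gamma=((\tr_\vp\gamma)^2-|\gamma|^2)\oo_\vp^2$. Thus $\|\pbp f\|_2=\|\Delta f\|_2$. By Chern-Weil theory, $\|Ric\|_2$ and $\|Rm\|_2$ are bounded in terms of $Ca(\vp)$ and the K\"ahler class \cite{Cal}.

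\subsection{Estimates of level sets}

The point of the first lemma is that a part of the scalar curvature only has to be small in $L^1$.

\begin{lem}\label{lem:level}
Let $n\geq2$. There are $\ee_0\in(0,1)$ and $C_0\geq1$, depending only on $\oo_g$, with the following property. Let $k\geq0$ and $0<m<1$. Suppose that $R+n\lambda\leq f_1+f_2$ on $\{G>k\}$, where $f_1,f_2\geq0$, $\|f_1\|_n\leq\ee_0$ and $\|f_2\|_1\leq\ee_0m^{1-1/n}$. Then
\[
\mu_\vp\{G>k'\}\leq m,\qquad k'=\max\{2k,\log(C_0/m)\}.
\]
\end{lem}

\begin{proof}
Put $a=\alpha/4$ and $\ee_0=a/4$. If the conclusion fails, choose $S\subset\{G>k'\}$ with $\mu_\vp(S)=m$. The function $f=\frac12(f_1/\ee_0+m^{-1/n}1_S)$ has $\|f\|_n\leq1$. Choose a smooth $\tilde f>0$ with $\|\tilde f\|_n=1$ and $\|(f-\tilde f)_+\|_1\leq\ee_0m^{1-1/n}$, and solve $\oo_\psi^n=\tilde f^n\oo_\vp^n$ with $\sup\psi=0$. The arithmetic-geometric mean inequality gives $\Delta\psi\geq2\tilde f-\tr_\vp\oo_g$. By \eqref{eq:G}, on the set $\Omega=\{G+a\psi>k\}\subset\{G>k\}$ we have
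\[
\Delta(G+a\psi)\geq am^{-1/n}1_S-f_2-(f-\tilde f)_+.
\]
The integral of the Laplacian of a smooth function over one of its superlevel sets is nonpositive. Hence $\mu_\vp(S\cap\Omega)\leq2\ee_0m/a=m/2$.

On $S\setminus\Omega$ we have $-a\psi\geq G-k\geq G/2$, so $e^{-\alpha\psi}\geq e^{2G}\geq e^{k'}e^F$. By \eqref{eq:alpha}, $\mu_\vp(S\setminus\Omega)\leq Ce^{-k'}<m/2$ if $C_0$ is large. This is a contradiction.
\end{proof}

\begin{lem}\label{lem:exp}
If $\Ent(\vp)\leq B$ and $\|(|r|-B)_+\|_n\leq\ee_0/2$, then $\mu_\vp\{G>k\}\leq Ce^{-k}$ for all $k\geq0$, and $\osc\vp\leq C$. Here $C=C(\oo_g,B)$.
\end{lem}

\begin{proof}
By \eqref{eq:G}, $\mu_\vp\{G>k_0\}\leq C/k_0$. So $f_1=(R+n\lambda)_+1_{\{G>k_0\}}$ has $\|f_1\|_n\leq\ee_0$ for some $k_0=k_0(\oo_g,B)$. Apply Lemma \ref{lem:level} with $f_2=0$ and arbitrary $m$, and then use (E).
\end{proof}

Next we convert such decay into a $C^0$ estimate. This is a form of Ko\l odziej's stability estimate \cite{Kol2}, proved in the manner of \cite{GPT}.

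\begin{lem}\label{lem:C0}
Let $n=2$, and let $\vp,\phi\in\cH$ with $\min\{\osc\vp,\osc\phi\}\leq B$. Suppose that $0<m\leq1/64$, $k\geq\log(1/m)$, and that the function $F$ of $\vp$ satisfies $\mu_\vp\{F>2^jk\}\leq64^{-j}m$ for all integers $j\geq0$. Then
\[
\sup(\phi-\vp)\leq C(\oo_g,B)\big(m^{-1/2}d_2(\vp,\phi)+k\sqrt m\big).
\]
\end{lem}

\begin{proof}
Let $u=\phi-\vp$ and $m_j=64^{-j}m$. We construct numbers $c_j$ with $\mu_\vp\{u\geq c_j\}\leq2m_j$, starting from $c_0=m^{-1/2}\|u\|_2+\sqrt m$.

Given $c_j$, put $\delta=2\sqrt{m_j}\leq1/4$. By (D) there is $\psi\in\cH$ with $\sup\psi=0$ and $\delta^2\oo_\psi^2>\oo_\vp^2$ on the compact set $\{u\geq c_j\}$. At a maximum point of
\[
(1-\delta)\phi+\delta\psi-\vp=u+\delta(\psi-\phi)=(1-\delta)u+\delta(\psi-\vp)
\]
we have $\delta\oo_\psi\leq\oo_\vp$, so $u<c_j$ there. Use the second expression if $\osc\phi\leq B$, and the third if $\osc\vp\leq B$. In both cases $u\leq c_j+2\delta(B-\psi)$ on $M$.

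Set $c_{j+1}=c_j+2\delta(B+A2^{j+1}k)$. By \eqref{eq:alpha},
\[
\mu_\vp\{u\geq c_{j+1}\}\leq\mu_\vp\{-\psi\geq A2^{j+1}k\}\leq m_{j+1}+Ce^{(1-\alpha A)2^{j+1}k}.
\]
Since $m_{j+1}\geq m^{j+2}\geq e^{-2^{j+1}k}$, this is at most $2m_{j+1}$ for a large $A=A(\oo_g)$. Therefore $\sup u\leq\lim c_j\leq c_0+Ck\sqrt m$, and (A) bounds $c_0$.
\end{proof}

\subsection{Estimates of the distribution of $R$}

Along a Calabi flow, let $\nu_t$ be the push-forward of $\mu_{\vp(t)}$ under $r(t):M\to\mathbb R$. Let $W$ be the quadratic Wasserstein distance between probability measures on $\mathbb R$. For $t<s$ put $v_{t,s}=v(\vp(t),\vp(s))/(s-t)$. The comparison in convex order used below is a case of Lempert's least action principle \cite{Lem}.

\begin{lem}\label{lem:slow}
For $t<s$ we have, with respect to $\mu_{\vp(t)}$,
\begin{equation}\label{eq:straight}
\|r(t)-v_{t,s}\|_2^2\leq Ca(t)-Ca(s).
\end{equation}
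If $t<s<s'$ and $s-t\leq\frac45(s'-t)$, then $W(\nu_t,\nu_s)^2\leq C(Ca(t)-Ca(s'))$ for a universal constant $C$.
\end{lem}

\begin{proof}
Let $\nu_{t,s}$ and $\bar E$ be the averages of $\nu_{t'}$ and $Ca(t')$ over $t'\in[t,s]$. By (A) and (B), $\|v_{t,s}\|_2^2\leq\bar E\leq\int r(t)v_{t,s}$. Hence
\[
0\leq\|r(t)-v_{t,s}\|_2^2\leq Ca(t)-2\bar E+\|v_{t,s}\|_2^2\leq Ca(t)-\bar E.
\]
This proves \eqref{eq:straight}, and also $\bar E-\|v_{t,s}\|_2^2\leq Ca(t)-Ca(s)$.

For $c\in\mathbb R$, compare the $d_1$-distance between the endpoints of the path $\vp(t')-c(t'-t)$, $t'\in[t,s]$, with its length. By (A),
\[
\int|v_{t,s}-c|\leq\int_{\mathbb R}|x-c|\,d\nu_{t,s}(x).
\]
Letting $c\to\pm\infty$ shows that the means agree. So the distribution of $v_{t,s}$ is dominated by $\nu_{t,s}$ in convex order, and the two have a martingale coupling \cite{Stra}. Its quadratic cost is the difference $\bar E-\|v_{t,s}\|_2^2$ of the second moments. Together with \eqref{eq:straight} this gives
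\[
W(\nu_t,\nu_{t,s})\leq2(Ca(t)-Ca(s))^{1/2}.
\]

We remove the averaging by an absorption argument familiar in optimal transport (cf. \cite{GHO}). Let $d=(Ca(t)-Ca(s'))^{1/2}$ and $\theta=(s-t)/(s'-t)\leq4/5$. Since $\nu_{t,s'}=\theta\nu_{t,s}+(1-\theta)\nu_{s,s'}$,
\[
W(\nu_t,\nu_{s,s'})\leq2d+\sqrt\theta\,W(\nu_{t,s},\nu_{s,s'})\leq4d+\sqrt\theta\,W(\nu_t,\nu_{s,s'}).
\]
Thus $W(\nu_t,\nu_{s,s'})\leq Cd$. Also $W(\nu_s,\nu_{s,s'})\leq2d$, and the second assertion follows.
\end{proof}

For a flow defined before a finite time $T$ we use the notation
\[
\tau=T-t,\qquad\sigma=\log\frac1\tau,\qquad t_i=T-4^{-i},\qquad e_i=Ca(t_i)-\lim_{t\to T}Ca(t).
\]
The sequence $e_i$ decreases to zero. Lemma \ref{lem:slow} gives
\begin{equation}\label{eq:slow}
W(\nu_{t_j},\nu_t)\leq C\sum_{i=j}^k(e_i-e_{i+2})^{1/2},\qquad t\in[t_j,t_{k+1}].
\end{equation}
Note that $\cT_\La$ and $\|(r-\La)_+\|_2$ are $1$-Lipschitz functions of $\nu_t$ with respect to $W$.

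\subsection{Estimates of $\|\vp(s)-\vp(t)\|_{C^0}$}

In the rest of Section 2 we assume $n=2$. We first show that, up to a logarithm, the potential moves at the rate predicted by parabolic scaling.

\begin{lem}\label{lem:rate}
Let $\vp(t)$, $t\in[0,T)$, be a Calabi flow on a surface, with $T<\infty$. There is $B\geq1$ such that, for all $t$ close to $T$ and all $s\in[t,T)$,
\begin{equation}\label{eq:rate}
Ca(t)+\osc\vp(t)\leq B,\qquad\|\vp(s)-\vp(t)\|_{C^0}+\|(G(t)-B\sigma^4)_+\|_2\leq B\sigma^2\sqrt\tau.
\end{equation}
\end{lem}

\begin{proof}
In this proof constants may depend on the flow, and $t$ is always close to $T$. Let $\vp_T\in\mathcal E^2$ be the $d_2$-limit of $\vp(t)$, so that $d_2(\vp(t),\vp_T)\leq C\tau$.

\emph{Step 1: The limit potential.}
Choose $s_i\to T$ such that $\nu_{s_i}$ converges weakly. The limit has finite second moment. So there is $\La_0\geq1$ such that, for each fixed $\La>\La_0$, we have $\|r1_{\{\La_0\leq|r|\leq\La\}}\|_2\leq\ee_0/2$ at time $s_i$ for all large $i$. By \eqref{eq:G} there is $k_0$, independent of $\La$, such that at these times
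\[
f_1=(R+2\lambda)_+1_{\{G>k_0,\ |r|\leq\La\}},\qquad f_2=(R+2\lambda)_+1_{\{|r|>\La\}}
\]
satisfy $\|f_1\|_2\leq\ee_0$ and $\|f_2\|_1\leq C/\La$. Since $\La$ is arbitrary, Lemma \ref{lem:level} gives
\[
\limsup_{i\to\infty}\mu_{\vp(s_i)}\{G>k\}\leq C_0e^{-k}
\]
for every large $k$. Hence $\mu_{\vp_T}(U)\leq e^k\int_U\oo_g^2+C_0e^{-k}$ for every open set $U$. Optimizing in $k$, we get $\mu_{\vp_T}(U)\leq C(\int_U\oo_g^2)^{1/2}$. So $\mu_{\vp_T}$ has a density in weak $L^2$, and hence in $L^{3/2}$.

By (D) and (E), $\vp_T$ is continuous, and for each $t$ there is $\hat\vp\in\cH$ with
\[
\|\hat\vp-\vp_T\|_{C^0}\leq\tau,\qquad\oo_{\hat\vp}^2=e^{\hat F}\oo_g^2,\qquad\int_Me^{3\hat F/2}\oo_g^2\leq C.
\]
In particular $|\hat\vp|\leq C$, $d_2(\vp(t),\hat\vp)\leq C\tau$ and $\mu_{\hat\vp}\{\hat F>k\}\leq Ce^{-k/2}$. Lemma \ref{lem:C0}, for the pair $(\hat\vp,\vp(t))$ with $m=\tau$ and $k=C\sigma$, gives
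\begin{equation}\label{eq:upper}
\vp(t)\leq\vp_T+C\sigma\sqrt\tau.
\end{equation}

\emph{Step 2: The set where $G$ is large.}
Write $\vp=\vp(t)$. We show that for some $C_1\geq1$,
\begin{equation}\label{eq:Gtail}
\mu_\vp\{G>k\}\leq C_1\tau/k\qquad\text{for all }k\geq\sigma^4.
\end{equation}
Let $H(k)=\int(F-k)_+$. Fix $k\geq2\sigma$ and put $m=\mu_\vp\{F>k\}$. We claim that
\begin{equation}\label{eq:H}
H(k)\leq C\tau+C\sigma^2m.
\end{equation}
This is clear if $F\leq k+1$ everywhere, so assume otherwise. The idea is to spread out the mass lying above the density $e^k$, as in partial balayage, and to compare $K$-energies.

Choose a smooth $F^\flat$ with $\min\{F,k\}\leq F^\flat\leq\min\{F,k+1\}$. Choose a smooth nondecreasing $\beta$ with $\beta=0$ on $(-\infty,0]$ and $\beta=1$ on $[\tau,\infty)$. By (D), with $\phi=\vp+c$ for a suitable constant $c$, there is $\psi\in\cH$ such that
\[
\oo_\psi^2=(e^{F^\flat}+a)\oo_g^2,\qquad a=\beta(\psi-\vp)(e^k+e^{\hat F}).
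\]
Put $\xi=\psi-\vp$. On $\{\xi<0\}$ we have $\pbp\xi\wedge(\oo_\vp+\oo_\psi)\leq0$. By the strong maximum principle, a negative minimum would make $\xi$ constant and $F^\flat\equiv F$. So $\xi\geq0$. At a maximum point of $\psi-\hat\vp$ we have $\oo_\psi^2\leq\oo_{\hat\vp}^2$, which forces $\xi<\tau$ there. With \eqref{eq:upper} this gives $\psi\leq\hat\vp+C\sigma\sqrt\tau$ on $M$.

Since $\int_Ma\,\oo_g^2=\int_M(e^F-e^{F^\flat})\oo_g^2\leq m$, we have $\mu_\vp\{\xi\geq\tau\}\leq2m$. By (A),
\[
d_2(\vp,\psi)\leq\|\xi\|_2\leq\tau+\|\hat\vp-\vp\|_2+C\sigma\sqrt{\tau m}\leq CD,\qquad D:=\tau+\sigma^2m.
\]
Integration by parts gives $\int_M\xi\,\oo_\psi^2\leq\int_M\xi\,\oo_\psi\wedge\oo_\vp\leq\int_M\xi\,\oo_\vp^2\leq CD$, and
\begin{align*}
\int_M\xi\,\oo_g\wedge(\oo_\vp+\oo_\psi)&=\int_M\xi\,\oo_\psi\wedge(\oo_\vp+\oo_\psi)+\int_M\psi\,(e^F-e^{F^\flat}-a)\,\oo_g^2\\
&\leq CD+Cm+\int_M|\psi-\hat\vp|\,\oo_\psi^2\leq CD.
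\end{align*}
Here we used $\psi\leq C$, $|\hat\vp|\leq C$, $a\,\oo_g^2\leq\oo_\psi^2$ and $d_2(\psi,\hat\vp)\leq CD$. By \eqref{eq:slope} and \eqref{eq:CT}, we conclude that $\Ent(\vp)-\Ent(\psi)\leq CD$.

For a lower bound, use the convex function $\Phi(x)=x\log x-(k+2)x$. We have $\Phi(e^{F^\flat})\leq0$ and $\Phi'(e^{F^\flat}+a)\leq1+(\hat F-k)_+$. Also $a\leq2e^{\hat F}$ on $\{\hat F>k\}$. Therefore
\begin{align*}
\Ent(\vp)-\Ent(\psi)&=\int_M\big(\Phi(e^F)-\Phi(e^{F^\flat})\big)\oo_g^2-\int_M\big(\Phi(e^{F^\flat}+a)-\Phi(e^{F^\flat})\big)\oo_g^2\\
&\geq\big(H(k)-2m\big)-\big(m+Ce^{-k/2}\big).
\end{align*}
Since $e^{-k/2}\leq\tau$, this proves \eqref{eq:H}.

Now $m=-H'(k)$ for almost every $k$, and $H(2\sigma)\leq C$. Integrating \eqref{eq:H}, we find
\[
H(k)\leq C\tau+C\exp\big(-(k-2\sigma)/(C\sigma^2)\big).
\]
So $H(\sigma^4/4)\leq C\tau$, and $\mu_\vp\{F>k/2\}\leq C\tau/k$ for $k\geq\sigma^4$. For such $k$ we also have $\mu_\vp\{G-F>k/2\}\leq C\tau^2/k^2$, because $\sup\vp\leq C$ and $\|\vp-\hat\vp\|_2\leq C\tau$. This proves \eqref{eq:Gtail}.

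\emph{Step 3: A conditional estimate.}
Let $\ee_1=\ee_0/24$. We say that $P(\La)$ holds at time $t$ if
\[
\mu_{\vp(t)}\{r>y\}\leq\ee_1^2y^{-2}\qquad\text{for all }y\geq\La.
\]
We claim that if $\La\geq\sigma^2\tau^{-1/2}$ and $P(\La)$ holds at time $t$, then
\begin{equation}\label{eq:cond}
\vp_T-\vp(t)\leq C\tau\La,\qquad\|(G(t)-C\tau\La^2)_+\|_2\leq C\tau\La,
\end{equation}
where $C$ is independent of $t$ and $\La$.

Put $m=\ee_1^2\La^{-2}$, $m_j=64^{-j}m$ and $k=C_1\tau/m$. Then $k\geq\sigma^4$, and $\log(C_0/m)\leq\log C_0+\sigma+\log k\leq k$. We show by induction that
\begin{equation}\label{eq:ind}
\mu_\vp\{G>2^jk\}\leq m_j.
\end{equation}
For $j=0$ this is \eqref{eq:Gtail}. Assume it for $j$, and set $y=\ee_1m_j^{-1/2}\geq\La$. By $P(\La)$,
\[
\int_{\{G>2^jk\}}(R+2\lambda)_+\leq(C+y)m_j+\ee_1^2/y\leq3\ee_1\sqrt{m_j}=\ee_0\sqrt{m_{j+1}}.
\]
Since $\log(C_0/m_{j+1})\leq(j+2)k\leq2^{j+1}k$, Lemma \ref{lem:level} with $f_1=0$ gives \eqref{eq:ind} for $j+1$.

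Summing \eqref{eq:ind}, we get $\|(G-k)_+\|_2\leq Ck\sqrt m\leq C\tau\La$. Lemma \ref{lem:C0} for the pair $(\vp(t),\hat\vp)$ gives the other inequality in \eqref{eq:cond}.

\emph{Step 4: Propagation in time.}
Let $y_i$ be the value of $\sigma^2\tau^{-1/2}$ at $t_i$. Suppose that $P(\La)$ holds at $t_i$ for some $\La\geq y_i$. By (A), \eqref{eq:upper} and \eqref{eq:cond}, we have $v_{t_i,t_{i+1}}\leq C_2\La$, where $C_2\geq1$ is independent of $i$ and $\La$. Fix an integer $L$ with $2^L\geq2C_2$. By \eqref{eq:straight} and \eqref{eq:slow},
\[
\|(r(t)-C_2\La)_+\|_2\leq CL\sqrt{e_i}\leq\ee_1/2,\qquad t\in[t_i,t_{i+L}],
\]
provided $i\geq i_0$, with $i_0$ independent of $\La$. By Chebyshev's inequality, $P(2C_2\La)$ holds on $[t_i,t_{i+L}]$.

Since $r(t_{i_0})$ is bounded, $P(Ay_{i_0})$ holds at $t_{i_0}$ for some $A\geq1$. As $y_{i+L}\geq2C_2y_i$, induction shows that $P(Ay_i)$ holds at $t_i$ for all $i\in i_0+L\mathbb N$. Consequently $P(2C_2A\sigma^2\tau^{-1/2})$ holds at every $t\geq t_{i_0}$. Now \eqref{eq:upper} and \eqref{eq:cond} give \eqref{eq:rate}.
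\end{proof}

\subsection{Estimates of the Calabi energy}

In this subsection we bound the energy which the flow can lose after a given time, in terms of the metric at that time. We begin with two inequalities whose constants depend only on the $L^2$ norm of the curvature.

\begin{lem}\label{lem:bochner}
If $Ca(\vp)\leq B$, then every smooth real function $f$ satisfies
\begin{align}
\|\Na f\|_4^2&\leq C\|f\|_{C^0}\big(\|\Delta f\|_2+\|f\|_{C^0}\big),\label{eq:GN}\\
\Big|\int r\,\Delta f\Big|&\leq CZ(\vp)^{1/2}\|f\|_2+C\|\Na f\|_4,\label{eq:korn}
\end{align}
where $C=C(\oo_g,B)$.
\end{lem}

\begin{proof}
Integration by parts gives $\|\Na f\|_4^2\leq C\|f\|_{C^0}\|\Na^2f\|_2$. Bochner's formula gives $\|\Na^2f\|_2^2\leq C\|\Delta f\|_2^2+C\|Ric\|_2\|\Na f\|_4^2$. These imply \eqref{eq:GN}.

For \eqref{eq:korn}, fix any number $z>Z(\vp)$. Let $X=\Na^{1,0}r$, $q=|X|^2=r_ir_{\bar i}$ and
\[
\beta=\beta(q)=(1+z^{-3/2}q)^{-2/3},\qquad\tilde X=\beta^{1/2}X,\qquad Y^2=\int\beta\big(|r_{\bar ik}|^2+|r_{\bar i\bar k}|^2\big).
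\]
Note that $-\frac23\beta\leq q\beta'\leq0$. Hence $\|\operatorname{div}\tilde X\|_2\leq CY$, and
\begin{equation}\label{eq:P}
\int\beta^{1/2}q=-\int r\operatorname{div}\tilde X\leq CY.
\end{equation}
Put $a_k=r_ir_{\bar ik}$ and $b_k=r_ir_{\bar i\bar k}$, so that $q_k=a_k+\bar b_k$. Integrating by parts,
\begin{align*}
\int\beta|r_{\bar ik}|^2&=-\int\beta\,r_ir_{\bar ik\bar k}-\int\beta'\big(|a|^2+a_kb_k\big),\\
\int\beta|r_{\bar i\bar k}|^2&=-\int\beta\,r_ir_{\bar i\bar kk}-\int\beta'\big(|b|^2+a_kb_k\big).
\end{align*}
Subtract these identities. The terms $a_kb_k$ cancel, and the third derivatives differ by a Ricci term. Since $|a|^2\leq q|r_{\bar ik}|^2$, we obtain
\[
\frac13\int\beta|r_{\bar ik}|^2\leq z+\int|Ric|\,\beta q.
\]
Now $(\beta q)^2\leq z^{3/2}\beta^{1/2}q$. By \eqref{eq:P}, $Y^2\leq4z+Cz^{3/4}Y^{1/2}$, and so $Y\leq C\sqrt z$.

Next, $|X-\tilde X|\leq\sqrt q\min\{1,z^{-3/2}q\}$. Treating $q\leq z^{3/2}$ and $q\geq z^{3/2}$ separately, we get $|X-\tilde X|^{4/3}\leq Cz^{-1/2}\beta^{1/2}q$. By \eqref{eq:P}, $\|X-\tilde X\|_{4/3}\leq C$. Therefore
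\[
\Big|\int r\Delta f\Big|=\Big|\int X(f)\Big|\leq\|\operatorname{div}\tilde X\|_2\|f\|_2+\|X-\tilde X\|_{4/3}\|\Na f\|_4\leq C\sqrt z\|f\|_2+C\|\Na f\|_4.
\]
Let $z\to Z(\vp)$.
\end{proof}

The next lemma says that one can move in the direction of the bounded part of $r$ for a time $h$, and decrease the $K$-energy by nearly the expected amount.

\begin{lem}\label{lem:test}
Let $Ca(\vp)+\osc\vp\leq B$. Let $h>0$, $\La\geq1$ and $\kappa\geq\max\{1,\log(1/h)\}$ satisfy $\ee:=\sqrt h\La\leq1$ and $\|(G-\kappa)_+\|_2\leq\kappa\sqrt h$. Then there is $\psi\in\cH$ with
\begin{equation}\label{eq:test}
\cK(\psi)+\frac{d_2(\vp,\psi)^2}{2h}\leq\cK(\vp)-\frac h2Ca(\vp)+h\delta,
\end{equation}
where $\delta=C(\oo_g,B)\big(\cT_\La(\vp)^2+hZ(\vp)+\kappa\sqrt\ee\big)$.
\end{lem}

\begin{proof}
\emph{Step 1: Smoothing.}
Choose a smooth function $r_1$ with $|r_1|\leq\min\{|r|,2\La\}$ and $|r-r_1|\leq(|r|-\La)_+$. The operator $S=(1-\sqrt h\Delta)^{-1}$ is a contraction of $C^0$, and $0\leq S\leq1$ on $L^2$. Put
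\[
w=S^2r_1,\qquad f=-\sqrt h\Delta w=S(1-S)r_1,\qquad b=\|(1-S)r_1\|_2\leq C.
\]
Then $|w|\leq2\La$, $|f|\leq4\La$, $\|f\|_2\leq b$ and $\|r_1-w\|_2\leq2b$. Also $-\sqrt h\Delta f=(1-S)^2r_1$ has $L^2$ norm at most $b$. By \eqref{eq:GN},
\begin{equation}\label{eq:w4}
h\|\Na w\|_4^2+h\|\Na f\|_4^2\leq C\ee.
\end{equation}
By \eqref{eq:korn}, $b^2=-\sqrt h\int r_1\Delta f\leq\cT_\La b+C\sqrt{hZ}\,b+C\sqrt\ee$. Hence
\begin{equation}\label{eq:b}
b^2+\|r-w\|_2^2\leq C\big(\cT_\La^2+hZ+\sqrt\ee\big).
\end{equation}

\emph{Step 2: The complex Hessian of $w$.}
Let $\gamma=h\pbp w$. Then $|\tr_\vp\gamma|\leq4\ee$ and $\|\gamma\|_2=\|\tr_\vp\gamma\|_2\leq\sqrt h\,b$. We claim that
\begin{equation}\label{eq:gamma}
\int_{\{|\gamma|\geq1/4\}}|\gamma|^2\leq Ch\sqrt\ee,\qquad\int(G-\kappa)_+|\gamma|^2\leq C\kappa h\ee.
\end{equation}
By the Weitzenb\"ock formula, the rough Laplacian of $\gamma$ is $h\pbp\Delta w+Rm*\gamma$. The first term has $L^2$ norm at most $b$. Integrating $\Delta\sqrt{1+|\gamma|^2}$ over $M$, we get
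\[
\int\frac{|\Na\gamma|^2}{(1+|\gamma|^2)^{3/2}}\leq C\|\gamma\|_2\big(b+\|Rm\|_2\big)\leq C\sqrt h.
\]
Let $\chi\in[0,1]$ be a fixed smooth function of $|\gamma|$, equal to $0$ for $|\gamma|\leq1/8$ and to $1$ for $|\gamma|\geq1/4$. Then $\|\Na\chi\|_2\leq Ch^{1/4}$, and $|\gamma|^4\leq|\gamma|^2$ on the support of $\Na\chi$. One integration by parts and \eqref{eq:w4} give
\[
\Big|\int_M\chi\,\gamma\wedge\gamma\Big|\leq Ch\|\Na\chi\|_2\|\Na w\|_4\|\gamma\|_2^{1/2}\leq Ch\sqrt\ee.
\]
Moreover $\int\chi(\tr_\vp\gamma)^2\leq C\ee^2\|\gamma\|_2^2\leq Ch\ee^2$. This proves the first inequality in \eqref{eq:gamma}.

For the second, let $\eta=S\big((G-\kappa)_++\sqrt h(|R|+2\lambda)\big)\in C^2(M)$. By \eqref{eq:G} and the maximum principle, $\eta\geq(G-\kappa)_+$. Also $\|\eta\|_2+\sqrt h\|\Delta\eta\|_2\leq C\kappa\sqrt h$. Two integrations by parts give
\[
\Big|\int_M\eta\,\gamma\wedge\gamma\Big|=h^2\Big|\int_M\pbp\eta\wedge\sqrt{-1}\partial w\wedge\bar\partial w\Big|\leq Ch^2\|\Delta\eta\|_2\|\Na w\|_4^2\leq C\kappa h\ee.
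\]
Since $\int\eta(\tr_\vp\gamma)^2\leq4\ee\|\eta\|_2\|\gamma\|_2\leq C\kappa h\ee$, the claim follows.

\emph{Step 3: The envelope.}
The form $\oo_\vp+\gamma$ need not be positive. Let $u$ be the largest $\oo_\vp$-plurisubharmonic function below $hw$, and let $N=\{u<hw\}$. Then $|u|\leq2h\La$. Write $(\oo_\vp+\gamma)^2=\rho\,\oo_\vp^2$. The bound for $\tr_\vp\gamma$ gives $\rho\leq9$. We have $\rho\geq1/2$ where $|\gamma|\leq1/4$, and $|\rho|\leq C|\gamma|^2$ elsewhere.

By (F), $\oo_{\vp+u}^2=1_{M\setminus N}\,\rho\,\oo_\vp^2$. Comparing total masses, we get $\int_N\rho=0$. So \eqref{eq:gamma} implies
\begin{equation}\label{eq:N}
\int_N(1+|\gamma|^2)\leq Ch\sqrt\ee.
\end{equation}
For $\theta\in[0,1]$, the forms $\oo_{\vp+\theta u}$ and $\oo_\vp+\theta\gamma$ are cohomologous and agree almost everywhere off $N$. Hence
\begin{equation}\label{eq:mass}
\int_N\oo_{\vp+\theta u}^2=\int_N(\oo_\vp+\theta\gamma)^2\leq Ch,\qquad\int_N\oo_g\wedge\oo_{\vp+u}=\int_N\oo_g\wedge(\oo_\vp+\gamma).
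\end{equation}
Off $N$ we have $\oo_{\vp+\theta u}^2=(1+O(\ee+|\gamma|^2))\oo_\vp^2$. Since $h\La\leq\ee$ and $h\La^2\leq\ee$, it follows that
\begin{equation}\label{eq:moments}
\Big|\int_Mu^p\,\oo_{\vp+\theta u}^2-h^p\int w^p\Big|\leq Ch^p\ee,\qquad p=1,2.
\end{equation}
Approximate $\vp+u$ uniformly by elements of $\cH$, and join these to $\vp$ by linear paths. In the limit we obtain
\begin{equation}\label{eq:dist}
d_2(\vp,\vp+u)^2\leq\int_0^1\!\!\int_Mu^2\,\oo_{\vp+\theta u}^2\,d\theta\leq h^2\big(\|w\|_2^2+C\ee\big).
\end{equation}

\emph{Step 4: The $K$-energy.}
By \eqref{eq:CT} and \eqref{eq:moments},
\[
\cK(\vp+u)-\cK(\vp)\leq\int_{M\setminus N}\rho\log\rho+Q(u)+h\underline R\int w+Ch\ee,
\]
where
\[
Q(u)=\int_MF(\oo_{\vp+u}^2-\oo_\vp^2)-\int_Mu\,Ric(\oo_g)\wedge(\oo_\vp+\oo_{\vp+u}).
\]
Almost everywhere off $N$, the form $\oo_\vp+\gamma$ is nonnegative with bounded trace, so $|\gamma|\leq C$ there. Since $\rho\log\rho\leq(\rho-1)^2+(\rho-1)$, we have
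\[
\int_{M\setminus N}\rho\log\rho\leq C\|\gamma\|_2^2+\mu_\vp(N)\leq Ch(b^2+\sqrt\ee).
\]
Using $Ric(\oo_\vp)=Ric(\oo_g)-\pbp F$, we find
\[
Q(hw)=-h\int_Mw\,Ric(\oo_\vp)\wedge(2\oo_\vp+\gamma)\leq-h\int Rw+Ch\ee.
\]
It remains to estimate
\begin{equation}\label{eq:Q}
Q(u)-Q(hw)=-\int_NF\rho+\int_N(hw-u)Ric(\oo_g)\wedge(\oo_{\vp+u}+\oo_\vp+\gamma).
\end{equation}
We have $-F\rho\leq9F_-+C|\gamma|^2(\kappa+(G-\kappa)_+)$. Since $\mu_\vp\{F<-y\}\leq e^{-y}$, we also have $\int(F_--2\kappa)_+\leq e^{-2\kappa}\leq h\ee$. By \eqref{eq:gamma} and \eqref{eq:N}, the first term of \eqref{eq:Q} is at most $C\kappa h\sqrt\ee$.

By \eqref{eq:N} and \eqref{eq:mass}, the second term is at most
\[
Ch\La\int_N(1+|\gamma|)\tr_\vp\oo_g\leq Ch\ee\,\|\tr_\vp\oo_g\|_2.
\]
For a large $A=A(\oo_g)$, the Chern-Lu inequality shows that $y=\log\tr_\vp\oo_g-A\vp$ satisfies $\Delta y\geq\tr_\vp\oo_g-|Ric|-C$. Since $\int e^y\Delta y\leq0$ and $\osc\vp\leq B$, this gives $\|\tr_\vp\oo_g\|_2\leq C$.

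Adding these estimates and \eqref{eq:dist}, we obtain
\[
\cK(\vp+u)+\frac{d_2(\vp,\vp+u)^2}{2h}\leq\cK(\vp)-\frac h2Ca(\vp)+\frac h2\|r-w\|_2^2+Ch(b^2+\kappa\sqrt\ee).
\]
Now use \eqref{eq:b}, and approximate $\vp+u$ by $\psi\in\cH$ as in (C).
\end{proof}

\begin{lem}\label{lem:drop}
Consider a Calabi flow on $[t,T)$, and let $h\geq2(T-t)$. If \eqref{eq:test} holds for $\vp=\vp(t)$ and some $\psi\in\cH$, then $Ca(t)-Ca(t+s)\leq8\delta$ for $0\leq s<T-t$.
\end{lem}

\begin{proof}
Put $E=Ca(t)$, $A(s)=\cK(\vp(t+s))-\cK(\psi)$ and $D(s)=d_2(\vp(t+s),\psi)^2$. Then $A(s)\geq A(0)-sE$. By \eqref{eq:EVI}, $D(s)\leq D(0)-2sA(0)+s^2E$. By \eqref{eq:slope}, $A(s)\leq(Ca(t+s)D(s))^{1/2}$. Therefore
\begin{align*}
(h-s)^2Ca(t+s)&\geq2(h-s)A(s)-D(s)\\
&\geq2hA(0)-D(0)-(2hs-s^2)E\geq(h-s)^2E-2h^2\delta,
\end{align*}
where the last step is \eqref{eq:test}. Since $h-s\geq h/2$, the assertion follows.
\end{proof}

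\subsection{Estimates of $\int R^2\log^{11}(e+|R|)$}

We now combine the slow variation of $\nu_t$ with Lemmas \ref{lem:test} and \ref{lem:drop}. The time $T$ in the next lemma is arbitrary, and need not be singular.

\begin{lem}\label{lem:decay}
Let $0<\tau_0\leq1/64$ and $B\geq1$. Suppose that a Calabi flow on a surface satisfies \eqref{eq:rate} for $T-\tau_0\leq t\leq s<T$. There are $c,C,j_0>0$, depending only on $\oo_g,B,\tau_0$, such that
\[
\cT_{4^j}(t)\leq C\exp(-cj^{1/3})\qquad\text{for all }j\geq j_0\text{ and }t\in[t_j,T).
\]
\end{lem}

\begin{proof}
By (A) and \eqref{eq:rate}, $|v_{t_j,t_{j+1}}|\leq C_3j^22^j$ for large $j$. So \eqref{eq:straight} and \eqref{eq:slow} give
\begin{equation}\label{eq:tail}
\cT_\La(t)\leq C\sum_{i=j}^k(e_i-e_{i+2})^{1/2}\qquad\text{if }\La\geq C_3j^22^j,\quad t\in[t_j,t_{k+1}].
\end{equation}

Let $K$ be a large integer, $\ell=\lceil K^{1/3}\rceil$ and $K/2\leq k\leq K$. Take
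\[
h=2\cdot4^{-k},\qquad\La=2^{k-\ell},\qquad j=k-2\ell.
\]
Since $Ca'=-2Z$, there is $t\in[t_k,t_{k+1}]$ with $hZ(t)\leq2(e_k-e_{k+1})$. Since $2^\ell\geq C_3K^2$, \eqref{eq:tail} and the Cauchy-Schwarz inequality give $\cT_\La(t)^2\leq C\ell(e_{k-2\ell}-e_{k+2})$. By \eqref{eq:rate}, Lemma \ref{lem:test} applies to $\vp(t)$ with $\kappa=CK^4$ and $\ee=2^{1/2-\ell}$. Lemma \ref{lem:drop} then gives
\[
e_{k+2}\leq C\ell(e_{k-2\ell}-e_{k+2})+\eta,\qquad\eta=CK^42^{-\ell/2}.
\]
Equivalently,
\[
e_{k+2}-\eta\leq\Big(1-\frac1{1+C\ell}\Big)(e_{k-2\ell}-\eta).
\]
We iterate this $\lfloor K/(4\ell+4)\rfloor$ times, starting from $k=K$, and obtain
\[
e_{K+2}\leq\eta+B\exp(-cK/\ell^2)\leq C\exp(-cK^{1/3}).
\]
Insert this in \eqref{eq:tail} with $\La=4^j$, and decrease $c$.
\end{proof}

Applied at a regular time, this lemma turns uniform integrability of $R^2$ into \eqref{eq:orlicz}.

\begin{lem}\label{lem:key}
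Let $0<\tau_0\leq1/64$. Suppose that a smooth Calabi flow on a surface satisfies
\[
Ca(t)\leq B,\qquad\Ent(t)\leq B,\qquad\cT_B(t)\leq\ee_0/2\qquad\text{for }t\in[T-\tau_0,T].
\]
Then at time $T$ we have $\int R^2\log^{11}(e+|R|)\leq C(\oo_g,B,\tau_0)$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:exp}, $\osc\vp(t)\leq C$ and $\mu_{\vp(t)}\{G>k\}\leq Ce^{-k}$ on the whole interval. In particular $\|(G-\sigma^4)_+\|_2^2\leq C\tau$. For $t\leq s<T$, apply Lemma \ref{lem:C0} to $\vp(t)$ and $\vp(s)$ in both orders, with $m=\tau$ and $k=C\sigma$. This gives $\|\vp(s)-\vp(t)\|_{C^0}\leq C\sigma\sqrt\tau$. So \eqref{eq:rate} holds with a constant depending only on $\oo_g$ and $B$.

Letting $t\to T$ in Lemma \ref{lem:decay}, we get at time $T$
\[
\int_{\{|r|>2\cdot4^j\}}r^2\leq4\cT_{4^j}(T)^2\leq C\exp(-cj^{1/3}),\qquad j\geq j_0.
\]
Multiply by $j^{11}$ and sum over $j$.
\end{proof}

\section{Proof of main theorems}

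\subsection{Proof of Theorem \ref{theo:1}}

Here $n\geq2$ is arbitrary. We first prove the metric estimate. Normalize $\sup\vp=0$. Constants depend only on $\oo_g$ and $B$, unless further dependence is shown.

\emph{Step 1: Barriers.}
By \eqref{eq:orlicz}, Lemma \ref{lem:exp} applies with a larger $B$. Thus $|\vp|\leq C$ and $\int e^{|F|/2}\leq C$.

Let $V\geq0$ be continuous with $\int V^n\log^{n+1}(e+V)\leq A$. Choose a smooth $\tilde V$ between $V+1$ and $V+2$, and solve $\oo_\psi^n=c\tilde V^n\oo_\vp^n$ with $\sup\psi=0$. Here $C(A)^{-1}\leq c\leq1$. Since
\[
\tilde V^nF_+^{n+1}\leq C\tilde V^n\log^{n+1}\tilde V+e^{F/4}F_+^{n+1},
\]
(E) gives $|\psi|\leq C(A)$. Also $\Delta(\psi-\vp)\geq nc^{1/n}V-n$. So a positive multiple of $\vp-\psi$, plus a constant, is a function $\xi$ with
\[
1\leq\xi\leq C(A),\qquad-\Delta\xi\geq V-C(A).
\]

First take $V=|R|+|F|$. Then $\Delta(\pm F-\lambda\vp-\xi)\geq|F|-C$, and the maximum principle gives $|F|\leq C$.

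Next, for general $V$ and smooth $\eta$, the inequality $\int\eta^2(-\Delta\xi)/\xi\leq\int|\Na\eta|^2$ gives
\begin{equation}\label{eq:hardy}
\int V\eta^2\leq C(A)\int(|\Na\eta|^2+\eta^2).
\end{equation}
Taking the supremum over $\|V\|_{n+1}\leq1$, we obtain the Sobolev inequality
\begin{equation}\label{eq:sob}
\|\eta^2\|_{(n+1)/n}\leq C\int(|\Na\eta|^2+\eta^2).
\end{equation}
Finally, suppose that $\int V^n\log^{4n+1}(e+V)\leq A$. For every $L\geq1$, \eqref{eq:hardy} applies to $L^3(V-e^L)_+$ with a constant independent of $L$. Hence
\begin{equation}\label{eq:form}
\int V\eta^2\leq C(A)\Big(L^{-3}\int|\Na\eta|^2+e^L\int\eta^2\Big).
\end{equation}

\emph{Step 2: Integral bounds for $n+\Delta_g\vp$.}
Let $v_a=e^{-a(F+\lambda_1\vp)}(n+\Delta_g\vp)$, where $\lambda_1=\lambda_1(\oo_g)$ is large. Since $F$ and $\vp$ are bounded, the inequalities of Chen-Cheng, in the form of \cite[Lemmas 2.3 and 2.8]{LZZ}, give for $p\geq2$
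\begin{align}
\int|\Na v_p^{p/2}|^2+\int v_p^{p+\frac1{n-1}}&\leq C(p)\int(1+|R|)v_p^p,\label{eq:v1}\\
\int|\Na v_2^{p/2}|^2&\leq Cp^2\int\big(1+|R|+|\Na F|^2+|\Na\vp|_g^2\big)v_2^p.\label{eq:v2}
\end{align}
By \eqref{eq:v1}, and \eqref{eq:form} with $L$ large, $\int v_p^{p+1/(n-1)}\leq C(p)\int v_p^p$. H\"older's inequality then bounds $\|n+\Delta_g\vp\|_p$ for every finite $p$. It follows that $\|\tr_\vp\oo_g\|_p\leq C(p)$. The elliptic estimate for $\Delta_g$ gives $|\Na\vp|_g\leq C$.

\emph{Step 3: The gradient of $F$.}
Put $f=1+|R|+\tr_\vp\oo_g$. Then $|\Delta F|\leq Cf$ and $\int f^n\log^{5n+1}(e+f)\leq C$. By \cite{CC} (see the proof of \cite[Lemma 2.5]{LZZ}), the function $U=e^{F/2}|\Na F|^2+e$ satisfies
\[
\Delta U\geq2e^{F/2}\operatorname{Re}\langle\Na F,\Na\Delta F\rangle-CfU.
\]
Let $a=4n+1$ and $\theta(U)=U^{n-2}\log^{a+1}U$, so that $U^{n-3}\log^aU\leq\theta'\leq C\theta/U$. Multiply by $\theta$, and integrate by parts in the terms containing $\Delta U$ and $\Na\Delta F$. This gives
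\[
\int\theta'|\Na U|^2\leq C\int f\big(\theta f+\theta U+\theta'\sqrt U|\Na U|\big),
\]
and hence $\int\theta'|\Na U|^2\leq C\int(f^2+fU)\theta$.

On the other hand, $U-e=2\langle\Na e^{F/2},\Na F\rangle$. Multiplying by $U^{n-1}\log^aU$ and integrating by parts, we get
\[
\int U^n\log^aU\leq C\int\big(fU^{n-1}+U^{n-3/2}|\Na U|\big)\log^aU.
\]
By the Cauchy-Schwarz inequality and the previous estimate,
\[
\int U^n\log^aU\leq C\int\big(f^2U^{n-2}+fU^{n-1}\big)\log^{a+1}U.
\]
Let $0<\delta<1$. Where $f\log U\leq\delta U$, the last integrand is at most $2\delta U^n\log^aU$. Elsewhere $U\leq C(\delta)f\log(e+f)$, and the integrand is at most $C(\delta)f^n\log^{n+a}(e+f)$. Taking $\delta$ small, we obtain $\int U^n\log^{4n+1}U\leq C$.

\emph{Step 4: Iteration.}
By Steps 2 and 3, \eqref{eq:form} applies to the coefficient in \eqref{eq:v2}. With $L=Cp^{2/3}$ we can absorb the gradient term, and get $\int|\Na v_2^{p/2}|^2\leq\exp(Cp^{2/3})\int v_2^p$. By \eqref{eq:sob},
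\[
\|v_2\|_{p(n+1)/n}\leq\exp(Cp^{-1/3})\|v_2\|_p.
\]
The exponents are summable over $p=2(1+1/n)^j$, $j\geq0$. So $v_2\leq C$. Together with $|F|\leq C$, this proves $C^{-1}\oo_g\leq\oo_\vp\leq C\oo_g$.

\medskip
To pass to the flow we use a blow-up argument, as in He \cite[Theorem 3.1]{He}.

\begin{lem}\label{lem:blowup}
Let $\vp(t)$, $t\in[0,T)$, $T\leq\infty$, be a Calabi flow which satisfies \eqref{eq:orlicz} uniformly. Suppose that there are automorphisms $\rho_t$ such that the metrics $\rho_t^*\oo_{\vp(t)}$ lie in $[\oo_g]$ and have uniformly bounded entropy. Then the curvature is uniformly bounded on $[0,T)$, and these metrics form a precompact family of smooth K\"ahler metrics.
\end{lem}

\begin{proof}
By the estimate just proved, the metrics $\rho_t^*\oo_{\vp(t)}$ are uniformly equivalent to $\oo_g$. We use two standard facts. First, by Streets \cite{St1} (see also \cite[Theorem 2.3]{LWZ1}), if $|Rm|\leq1$ on a time interval of length one, then all covariant derivatives of $Rm$ are uniformly bounded at its end. Second, a K\"ahler metric with such bounds, which is uniformly equivalent to the Euclidean metric in a holomorphic chart, has interior $C^k$ bounds in that chart. Indeed, its injectivity radius is bounded below and the coordinate functions are harmonic. So it suffices to bound the curvature.

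If it is unbounded, choose $x_i\in M$ and $s_i\to T$ with
\[
Q_i=|Rm|(x_i,s_i)=\max_{M\times[0,s_i]}|Rm|\to\infty.
\]
Consider the metrics $Q_i\rho_{s_i}^*\oo_{\vp(s_i)}$ in holomorphic coordinates centered at $\rho_{s_i}^{-1}(x_i)$ and dilated by $\sqrt{Q_i}$. A subsequence converges smoothly to a K\"ahler metric $g_\infty$ on $\mathbb C^n$. It is uniformly equivalent to the Euclidean metric, and $|Rm|(0)=1$.

The integral of $|R|^n$ is scale invariant, and by \eqref{eq:orlicz} it tends to zero on sets whose volume tends to zero. So $g_\infty$ is scalar flat. Then $\log\det g_\infty$ is bounded and harmonic, hence constant by Moser's Harnack inequality. An entire solution of $\det(u_{i\bar j})=\mathrm{const}>0$ with bounded positive complex Hessian has constant complex Hessian \cite{RS}. Thus $g_\infty$ is flat, a contradiction.
\end{proof}

If $T<\infty$, the entropy is bounded by \eqref{eq:ent}, and Lemma \ref{lem:blowup} applies with $\rho_t=\mathrm{id}$. A Calabi flow with bounded Ricci curvature extends past $T$ by \cite{CH1}. This completes the proof of Theorem \ref{theo:1}.\qed

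\subsection{Proof of Theorem \ref{theo:2}}

Suppose that the maximal existence time $T$ is finite. By Lemmas \ref{lem:rate} and \ref{lem:decay}, there is $j$ such that $\cT_{4^j}(t)\leq\ee_0/2$ for $t\in[t_j,T)$. The flow is smooth on $[0,t_j]$, the Calabi energy decreases, and the entropy is bounded by \eqref{eq:ent}. So there is $B$ with
\[
Ca(t)\leq B,\qquad\Ent(t)\leq B,\qquad\cT_B(t)\leq\ee_0/2\qquad\text{for all }t\in[0,T).
\]
Let $\tau_0=\min\{T/2,1/64\}$, and apply Lemma \ref{lem:key} on $[t-\tau_0,t]$ for each $t\in[\tau_0,T)$. Since $5n+1=11$, we find that \eqref{eq:orlicz} holds uniformly on $[0,T)$. By Theorem \ref{theo:1} the flow extends past $T$, a contradiction.\qed

\subsection{Proof of Theorem \ref{theo:3}}

Take $\oo_g=\oo_e$. By Theorem \ref{theo:2}, $\vp(t)$ exists for all time. Let $\psi(t)$ be the Calabi flow with $\psi(0)=0$. Since $\oo_e$ is extremal, $\oo_{\psi(t)}=\Theta_t^*\oo_e$ for a one-parameter group of automorphisms $\Theta_t$. In particular $|\partial_t\psi|\leq B_0:=\max|R(\oo_e)-\underline R|$. The distance between two Calabi flows is nonincreasing \cite{CalChen,BDL}, so $d_2(\vp(t),\psi(t))\leq C$.

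\emph{Step 1: Entropy.}
The metric $\Theta_{-t}^*\oo_{\vp(t)}$ has the potential $(\vp(t)-\psi(t))\circ\Theta_{-t}$, whose distance from $0$ is $d_2(\vp(t),\psi(t))\leq C$. The flow starting from this potential moves a bounded distance in unit time. By \eqref{eq:ent}, the entropy of $\Theta_{-t}^*\oo_{\vp(t+s)}$ is bounded uniformly for $t\geq0$ and $s\in[0,1]$.

\emph{Step 2: Uniform integrability.}
Let $E=\lim_{t\to\infty}Ca(t)$. Fix $t$, put $v=v(\vp(t),\psi(s))/(s-t)$, and let $s\to\infty$. By (A), $|v|\leq B_0+o(1)$ and $\|v\|_2^2\leq E+o(1)$. By \eqref{eq:slope}, $\cK(\psi(s))\leq\cK(\vp(s))+C$, and so
\[
\int r(t)\,v\geq\frac{\cK(\vp(t))-\cK(\psi(s))}{s-t}\geq E-o(1).
\]
Thus $\|r(t)-v\|_2^2\leq Ca(t)-E+o(1)$. It follows that $\cT_{B_0}(t)^2\leq Ca(t)-E$, which tends to zero as $t\to\infty$.

\emph{Step 3: Convergence.}
For large $t$, Lemma \ref{lem:key} applies to the flows $s\mapsto\Theta_{-t}^*\oo_{\vp(t+s)}$ with uniform constants. Hence \eqref{eq:orlicz} holds uniformly on $[0,\infty)$. By Lemma \ref{lem:blowup}, the curvature is uniformly bounded and the metrics $\Theta_{-t}^*\oo_{\vp(t)}$ are precompact in $C^\infty$.

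The function $Z(t)$ is integrable and has bounded derivative, so $Z(t)\to0$. Every limit of these metrics as $t\to\infty$ is therefore extremal. By the uniqueness of extremal metrics \cite{BB}, it is the pull-back of $\oo_e$ by an automorphism. So the $C^\infty$ distance from $\oo_e$ to the orbit of $\oo_{\vp(t)}$ tends to zero, which gives the automorphisms $\rho_t$.

Finally, \cite[Theorem 1.3]{LZZ} states that in an extremal class, for an initial metric invariant under the imaginary part of the extremal vector field, a uniform bound for $\|R\|_p$ with $p>n$ implies exponential convergence of the modified flow to an extremal metric. We have just proved such a bound. If $\oo_e$ has constant scalar curvature, the extremal vector field is zero, so the invariance condition is empty and the modified flow is the Calabi flow.\qed

\end{document}
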